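\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conventions}{Conventions}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Termination of Flips on Varieties of Calabi--Yau Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every minimal model program for a klt pair of Calabi--Yau type terminates, in any dimension and for any choice of extremal rays. The number of steps is bounded in terms of the dimension and the denominators of a Calabi--Yau boundary.

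If the variety is rationally connected and $\Q$-factorial, termination holds for every log canonical pair on it. No bigness or pseudo-effectivity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\numberwithin{equation}{section}
\setcounter{section}{-1}

\section{Introduction}

\subsection{Background review}

Let $(X,\Delta)$ be a complex projective pair. A \emph{step} of its minimal model program (MMP) is a diagram
\[
\xymatrix{X\ar[rd]\ar@{-->}[rr]&&X^+\ar[ld]\\&V}
\]
of birational morphisms between normal projective varieties. Here $X\to V$ is not an isomorphism, $X^+\to V$ is small, and both $-(K_X+\Delta)$ and $K_{X^+}+\Delta^+$ are ample over $V$, where $\Delta^+$ is the transform of $\Delta$. Divisorial contractions and flips are the basic examples. The \emph{termination conjecture} asserts that for log canonical (lc) pairs there is no infinite sequence of steps.

The conjecture holds in dimension three \cite{Ka,Sh96}. In dimension four, Alexeev--Hacon--Kawamata \cite{AHK} treated klt pairs with $-(K_X+\Delta)$ effective, and the general case with rational boundary is in \cite{OAI}. Ji \cite{Ji} treats flips starting from Gorenstein terminal varieties of dimension at most six. If the rays are chosen by \emph{scaling} an ample divisor, termination holds in all dimensions \cite{BCHM,HW}.

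For arbitrary choices of rays, Shokurov \cite{Sh04} reduced termination to two conjectures on minimal log discrepancies. One of them, lower semicontinuity, was recently proved by Landi \cite{La}. The other, the ascending chain condition, is open.

The closest earlier result is due to Hashizume \cite{Ha}, building on Han--Qi--Zhuang \cite{HQZ}. He proves termination in all dimensions for klt pairs with $\Delta$ or $K_X+\Delta$ big, and deduces it for the $K_X$-MMP when $-K_X$ is big. His proof shows that only finitely many marked models can be reached from a given pair.

In this paper we study the boundary case of anticanonical positivity. A pair $(X,\Delta)$ is of \emph{Calabi--Yau type} if there is a divisor $B\ge\Delta$ with $(X,B)$ klt and $K_X+B\sim_\Q0$. Every klt pair with $-(K_X+\Delta)$ semiample is an example. Finiteness of marked models fails in this class: a general rational elliptic surface already admits infinitely many first steps. We show instead that, after a $K$-trivial factor is split off, the models lie in a bounded family once the markings are forgotten. A strictly decreasing invariant then bounds the length of the program.

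\subsection{Outline of the contents}

\begin{conventions}
We work over $\mathbb{C}$ and use the terminology of \cite{KM}. Unless stated otherwise, varieties are normal and projective, and boundaries are effective $\Q$-divisors. Log discrepancies are written $A(E;X,\Delta)$.

A \emph{Calabi--Yau pair} is a klt pair $(X,B)$ with $K_X+B\sim_\Q0$. It has \emph{index $N$} if $N(K_X+B)\sim0$, where $N$ need not be minimal. Its log discrepancies then lie in $\frac1N\Z_{>0}$. Its push-forward under a birational contraction is a Calabi--Yau pair of index $N$ with the same log discrepancies.

A \emph{couple} $(X,G)$ is a variety with a reduced divisor. A set of $n$-dimensional couples is \emph{bounded} if there is a constant $c$ such that each member has a very ample divisor $L$ with $L^n\le c$ and $(G.L^{n-1})\le c$.
\end{conventions}

\subsubsection{Uniform termination}
Our main result covers all pairs of Calabi--Yau type.

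\begin{theorem}[Uniform termination]\label{main}
For positive integers $n,N$ there is a constant $C(n,N)$ with the following property. Let $(X,B)$ be a Calabi--Yau pair of dimension $n$ with $NB$ integral. Let $(X,\Delta)$ be a klt pair with $\Supp\Delta\subset\Supp B$. Then every $(K_X+\Delta)$-MMP has at most $C(n,N)$ steps.
\end{theorem}

The bound involves neither the Picard number of $X$ nor the coefficients of $\Delta$.

\subsubsection{Arbitrary boundaries}
On rationally connected varieties the boundary need not be related to $B$.

\begin{theorem}[Arbitrary boundaries]\label{arbitrary}
Let $X$ be a $\Q$-factorial rationally connected variety which carries a Calabi--Yau pair. Then for every lc pair $(X,\Delta)$, every sequence of $(K_X+\Delta)$-flips and divisorial contractions of extremal rays is finite.
\end{theorem}

\subsubsection{Boundedness near a prescribed polarization}
Both theorems rest on the following statement. The open set $\Omega$ is included so that it can be proved by induction on the dimension.

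\begin{theorem}[Boundedness]\label{bounded}
For positive integers $n,N$ there is a bounded set $\mathfrak{B}$ of couples with the following property. Let $(X,B)$ be a $\Q$-factorial rationally connected Calabi--Yau pair of dimension $n$ and index $N$. Let $\Omega$ be a nonempty open subset of the ample cone of $X$. Then $\Omega$ contains the class of an effective $\Q$-divisor $D$ with $(X,\Supp(B+D))\in\mathfrak{B}$.
\end{theorem}

The idea is as follows. The $K_X$-MMP with scaling of a class $H\in\Omega$ gives a map $\phi:X\dashrightarrow Y$ and a Mori fibre space $f:Y\to Z$. Since $-K_X\equiv B$, we obtain
\[
H\equiv\lambda B+\phi^*f^*H_Z+E,
\]
with $\lambda\ge0$ and $E$ effective and $\phi$-exceptional. By induction, $H$ lies in a cone spanned by boundedly many prime divisors on a bounded model. Such a cone contributes only finitely many ample models, uniformly in families.

The quoted results are collected in \S\ref{s:families}. The finiteness of ample models is proved in \S\ref{s:nef}, the induction in \S\ref{s:induction}, and termination in \S\ref{s:termination}.

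\begin{remark}
Boundedness of this kind was conjectured by McKernan--Prokhorov \cite{MP}. Up to isomorphism in codimension one it is due to Birkar \cite{Bi23}, following the method of towers of Mori fibre spaces in \cite{DCS,BDCS}. Polytopes of effective divisors have been applied to the cone conjecture in \cite{LZ,GLSW}.

The recent preprint \cite{RC} concerns the cone conjecture and the boundedness of rationally connected pairs. We do not use it and have not compared statements. We therefore claim no priority for Theorem \ref{bounded}, which is proved here in the form we need. The contribution of this paper is Theorems \ref{main} and \ref{arbitrary}.
\end{remark}

\begin{remark}
We do not prove the termination conjecture in general. Our results do not cover varieties that carry only a non-klt Calabi--Yau boundary. Nor do they cover $D$-flops on a canonical variety with trivial canonical class.
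\end{remark}

\section{Bounded families of Calabi--Yau pairs}\label{s:families}

\subsection{Quoted results}
Besides \cite{KM} and \cite{BCHM}, we use the following.

\begin{itemize}
\item[(MM)] Let $(X,\Delta)$ be a $\Q$-factorial klt pair with $\R$-boundary, projective over a quasi-projective variety $S$. If $K_X+\Delta$ is pseudo-effective over $S$, then the MMP over $S$ with scaling of an ample divisor terminates.

For $\Q$-boundaries and $S$ a point, see \cite{HW}. The relative case follows by compactifying and adding a general boundary pulled back from a sufficiently ample divisor on the base. The existence of minimal models passes to $\R$-boundaries by \cite[Theorem A]{LT}, and it implies termination with scaling by \cite[Theorem 1.9]{Bi12}.

\item[(A)] Let $(Y,B)$ be a Calabi--Yau pair and $Y\to Z$ a contraction. In the canonical bundle formula $K_Z+B_Z+M_Z\sim_\Q0$, the moduli b-divisor descends to a nef and abundant divisor on some model of $Z$. In particular, $Z$ carries a Calabi--Yau pair \cite{Am05}.

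\item[(B1)] In the setting of (A), assume that $(Y,B)$ is $\epsilon$-lc of dimension $n$ and that $-K_Y$ is big over $Z$. Then the coefficients of the discriminant b-divisor are at most $1-\delta$, where $\delta=\delta(n,\epsilon)>0$ \cite{Bi23}.

\item[(B2)] The rationally connected $n$-folds which carry an $\epsilon$-lc Calabi--Yau pair are bounded up to isomorphism in codimension one \cite{Bi23}.

\item[(B3)] Fix $n,c$ and $\epsilon>0$. Let $(Y,\Gamma)$ be an $\epsilon$-lc pair of dimension $n$ whose nonzero coefficients are at least $\epsilon$. Let $f:Y\to Z$ be a contraction with $-K_Y$ big over $Z$ and $K_Y+\Gamma\sim_\Q f^*J$. Suppose that $L$ is very ample on $Z$, that $L^{\dim Z}\le c$, and that $L-J$ is ample. Then the couples $(Y,\Supp\Gamma)$ are bounded \cite{Bi24}.

\item[(P)] A Calabi--Yau pair $(X,B)$ has a finite cover, \'etale in codimension one, on which it pulls back to $(F\times Y,B_F\times Y)$. Here $(F,B_F)$ is a rationally connected Calabi--Yau pair and $K_Y\sim_\Q0$ \cite{MW}.

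\item[(V)] The normalized volume $\widehat{\mathrm{vol}}$ of klt singularities is positive and lower semicontinuous in $\Q$-Gorenstein flat families \cite{BL}. At an $n$-dimensional klt point, every $\Q$-Cartier Weil divisor has Cartier index at most $n^n/\widehat{\mathrm{vol}}$ \cite[Corollary 1.4]{XZ}.
\end{itemize}

Landi's theorem is needed only for Theorem \ref{arbitrary} and is recalled in \S\ref{ss:arbitrary}.

\subsection{Spreading out}\label{ss:spread}
The members of a bounded set of couples are fibres of a projective family over a scheme of finite type. By noetherian induction, a uniform statement about them may be proved under the following assumptions.

The base $S$ is a smooth variety in which the parameters of the members are dense. We may shrink $S$, or replace it by a finite \'etale cover, finitely many times. Thus any finite diagram of varieties and divisors over the geometric generic point $\bar\eta$ extends over $S$. We may assume that its varieties have normal fibres and its prime divisors have integral fibres. We may also assume that log resolutions, exceptional divisors and given linear equivalences specialize to every fibre.

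Suppose that the members are Calabi--Yau pairs of index $N$, with the boundary among the marked divisors. Then so is the fibre over $\bar\eta$. Indeed, the sheaf $\mathcal{O}(N(K+B))$ commutes with restriction to general fibres, and it is trivial on a dense set of them. Hence it is trivial after shrinking $S$. The klt condition is read off from a log resolution.

The residue field of $\bar\eta$ is abstractly isomorphic to $\mathbb{C}$, so all quoted results apply over it.

\subsection{Cartier indices}
The first lemma is known; see \cite{Bi23}. The second is the argument used in \cite{HQZ}.

\begin{lemma}\label{l:index}
A rationally connected Calabi--Yau pair $(F,B)$ of dimension $n$ with $NB$ integral has index $N'$, for some $N'$ depending only on $n$ and $N$.
\end{lemma}

\begin{proof}
The pair is $\epsilon$-lc for some $\epsilon=\epsilon(n,N)>0$ by \cite[Lemma 2.48]{Bi19}. By (B2), $F$ is isomorphic in codimension one to a bounded variety $F'$.

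The class group of $F'$ is finitely generated, since $F'$ is rationally connected. By Kummer theory its torsion subgroup is $\mathrm{Hom}(H_1(F'_{\rm reg},\Z),\Q/\Z)$. The spaces $F'_{\rm reg}$ have finitely many homeomorphism types. Hence the torsion class $N(K_F+B)$ has bounded order.
\end{proof}

\begin{lemma}\label{l:cartier}
Consider Calabi--Yau pairs $(X,B)$ of index $N$ with $(X,\Supp B)$ in a bounded set. There is an integer $r>0$ such that $rD$ is Cartier for every $\Q$-Cartier Weil divisor $D$ on any such $X$.
\end{lemma}

\begin{proof}
Take a family $\mathcal{X}\to S$ as in \S\ref{ss:spread}, and apply (V) to the diagonal section of $\mathcal{X}\times_S\mathcal{X}\to\mathcal{X}$. The closed sets $\{\widehat{\mathrm{vol}}\le1/k\}$ decrease with $k$ and have empty intersection, so one of them is empty. The second part of (V) gives the claim.
\end{proof}

\section{Nef models of effective divisors}\label{s:nef}

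\subsection{Finiteness over a polytope}
Let $(T,B)$ be a $\Q$-factorial Calabi--Yau pair of dimension $n$. For an effective $\R$-divisor $D$, a \emph{$D$-MMP} is a $(K_T+B+\epsilon D)$-MMP with $\epsilon>0$ small. By (MM), a $D$-MMP with scaling ends with a model on which $D$ is nef.

\begin{definition}
Let $\phi:T\dashrightarrow T'$ be a birational contraction to a $\Q$-factorial variety, resolved by $p:W\to T$ and $q:W\to T'$. For an $\R$-divisor $D$ on $T$ write
\[
p^*D=P_\phi(D)+N_\phi(D),\qquad P_\phi(D):=q^*\phi_*D.
\]
The divisor $N_\phi(D)$ is $q$-exceptional. We call $\phi$ \emph{$D$-nonpositive} if $N_\phi(D)\ge0$. Let $\cC_\phi$ be the convex cone of effective $\R$-divisors $D$ such that $\phi$ is $D$-nonpositive and $\phi_*D$ is nef.
\end{definition}

Every effective $\R$-divisor lies in some $\cC_\phi$. Moreover, $\cC_\phi$ meets the span of finitely many prime divisors in a rational polyhedral cone. Indeed, nonpositivity is given by finitely many rational inequalities. For nefness we use Shokurov's theorem \cite[Proposition 3.2]{Bi11}: the $\R$-boundaries $\Gamma$ supported on a fixed divisor, with $(T',\Gamma)$ lc and $K_{T'}+\Gamma$ nef, form a rational polytope. We apply it near $\Gamma=\phi_*B$.

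\begin{lemma}\label{l:face}
If $D_1,D_2\in\cC_{\psi}$ and $D_1+D_2\in\cC_\phi$, then $D_1,D_2\in\cC_\phi$.
\end{lemma}

\begin{proof}
Choose $W$ resolving both maps, and put $D=D_1+D_2$. The negativity lemma over the target of $\phi$ gives $N_\psi(D)\ge N_\phi(D)$. By symmetry they are equal, so
\[
P_\psi(D_1)+P_\psi(D_2)=q^*\phi_*D.
\]
Both summands are nef, so both are numerically trivial over $T'$. Since $T'$ is $\Q$-factorial, $P_\psi(D_i)=q^*q_*P_\psi(D_i)$.

Also $0\le N_\psi(D_i)\le N_\phi(D)$, so $N_\psi(D_i)$ is $q$-exceptional. Thus $q_*P_\psi(D_i)=\phi_*D_i$. Hence $P_\phi(D_i)=P_\psi(D_i)$ is nef and $N_\phi(D_i)=N_\psi(D_i)\ge0$.
\end{proof}

The next statement is a form of Shokurov's geography of models \cite{Sh96,SC}. We include a proof to show that (MM) suffices for it.

\begin{proposition}\label{p:geography}
Every polytope $\cP$ of effective $\R$-divisors on $T$ is covered by finitely many cones $\cC_\phi$.
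\end{proposition}

\begin{proof}
We use induction on $\dim\cP$, for all $T$ at once. The case of a point is (MM). By compactness it is enough to cover a neighbourhood in $\cP$ of a given point $D_0$.

Run a $D_0$-MMP with scaling. Its finitely many steps are $D$-negative for all $D\in\cP$ close to $D_0$. After shrinking $\cP$ and passing to the last model, we may assume that $D_0$ is nef.

By rational polyhedrality, $D_0=\sum r_kD^{(k)}$ with $r_k>0$ and each $D^{(k)}$ nef and Cartier. Choose $\epsilon>0$ such that $(T,B+\epsilon D')$ is klt for all $D'\in\cP$. Then choose $t\in(0,1)$ with
\begin{equation}\label{e:t}
(1-t)r_k>2nt/\epsilon\qquad\text{for all }k.
\end{equation}

Let $D=(1-t)D_0+tD'$ with $D'\in\cP$. We claim that each step of a $D$-MMP is $D^{(k)}$-trivial for all $k$. Suppose this holds up to some stage. Then the $D^{(k)}$ are still nef and Cartier, by the contraction theorem. The steps so far are $D'$-negative, so the pair with boundary $B+\epsilon D'$ is still klt.

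The next ray is $D$-negative, hence $D'$-negative. By the bound on lengths of extremal rays it contains a curve $\ell$ with $(D'.\ell)\ge-2n/\epsilon$. If some $(D^{(k)}.\ell)$ were positive, then \eqref{e:t} would give $(D.\ell)>0$. This proves the claim. In particular, $D_0$ and $D$ lie in a common cone $\cC_\psi$.

Now consider the neighbourhood
\[
\cP_1:=(1-t/2)D_0+(t/2)\cP
\]
of $D_0$ in $\cP$. By induction its boundary is covered by finitely many cones $\cC_\phi$. Each boundary point has the form $D_1=(D_0+D)/2$ with $D$ as above. If $D_1\in\cC_\phi$, then $D_0\in\cC_\phi$ by Lemma \ref{l:face}, so the segment from $D_0$ to $D_1$ lies in $\cC_\phi$. These segments cover $\cP_1$.
\end{proof}

\subsection{Ample models in families}
To spread out Proposition \ref{p:geography} we need nefness to hold on an open set of fibres.

\begin{lemma}\label{l:open}
Let $(\mathcal{T},\mathcal{B})$ be a klt pair, projective over a quasi-projective variety $S$, with $K_{\mathcal{T}}+\mathcal{B}\sim_\Q0$ over $S$. Let $\mathcal{D}$ be an effective $\Q$-Cartier divisor which is nef on the generic fibre. Then $\mathcal{D}$ is nef on all fibres over a dense open subset of $S$.
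\end{lemma}

\begin{proof}
Pass to a small $\Q$-factorialization, and run a $(K_{\mathcal{T}}+\mathcal{B}+\epsilon\mathcal{D})$-MMP over $S$ with scaling. By (MM), $\mathcal{D}$ becomes nef over $S$ after finitely many steps. No step contracts a curve in the generic fibre. So all the steps are isomorphisms over a dense open subset of $S$.
\end{proof}

\begin{proposition}\label{p:family}
Fix $N$ and a bounded set $\mathfrak{B}'$ of couples. Consider crepant birational Calabi--Yau pairs $(X,B)$ and $(X',B')$ of index $N$, an effective ample $\Q$-divisor $D$ on $X$, and a couple $(X',G')\in\mathfrak{B}'$. Suppose that $G'$ contains
\begin{itemize}
\item[(i)] the components of $B'$,
\item[(ii)] the prime divisors on $X'$ which are transforms of components of $D$,
\item[(iii)] the prime divisors on $X'$ which are exceptional over $X$.
\end{itemize}
Then the couples $(X,\Supp(B+D))$ are bounded.
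\end{proposition}

\begin{proof}
We place the triples $(X',B',G')$ in a family over $S$ as in \S\ref{ss:spread}.

Step 1. Over $\bar\eta$, let $(T,B_T)$ be a $\Q$-factorial terminalization of the fibre \cite[Corollary 1.4.3]{BCHM}. Thus $(T,B_T)$ is a Calabi--Yau pair, and every divisor exceptional over $T$ has log discrepancy greater than $1$. Call a prime divisor on $T$ \emph{marked} if it is extracted by the terminalization or is the transform of a component of $G'$.

By Proposition \ref{p:geography}, the cone spanned by the marked divisors is a finite union of rational polyhedral cones $\cC_l\subset\cC_{\phi_l}$, where $\phi_l:T\dashrightarrow T_l$. Choose integral generators for the extremal rays of each $\cC_l$.

For a face $\sigma$ of $\cC_l$, let $D_\sigma$ be the sum of its generators. If the nef divisor $\phi_{l*}D_\sigma$ is big, it is semiample by the base point free theorem. It then defines a birational morphism $T_l\to V_{l,\sigma}$ onto a normal variety.

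We spread out this finite collection of data. The terminal condition is visible on a log resolution on which the components of the transform of $B_T$ are disjoint, so it holds on each fibre $T_s$. Nonpositivity is a condition on coefficients on a common resolution, so it also passes to the fibres. By Lemma \ref{l:open}, we may assume that the generators of $\cC_l$ are nef on every $T_{l,s}$.

Step 2. Let $(X,B,D)$ be associated with the fibre $X'$ over $s\in S$. Every prime divisor on $X$ has log discrepancy at most $1$, so it appears on $T_s$. Hence $T_s\dashrightarrow X$ is a birational contraction. Resolve it by $p:W\to T_s$ and $q:W\to X$, and put
\[
\tilde D:=p_*q^*D.
\]
By (ii) and (iii), $\tilde D$ is a nonnegative combination of marked divisors. In particular it is $\Q$-Cartier.

By the negativity lemma, $p^*\tilde D-q^*D$ is effective. It is $p$-exceptional, hence $q$-exceptional. So $\tilde D$ is big, and $X$ is $\Proj$ of its section ring.

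Identify $\tilde D$ with the same combination of marked divisors on $T$. It lies in the relative interior of a face $\sigma$ of some $\cC_l$. Its transform on $T_{l,s}$ is nef and big and has the same section ring. So there is a birational morphism $T_{l,s}\to X$ which contracts exactly the $\tilde D$-trivial curves.

Both $\tilde D$ and $D_\sigma$ are strictly positive combinations of the generators of $\sigma$, and these generators are nef on $T_{l,s}$. Hence on $T_{l,s}$ the divisor $D_\sigma$ is big and is trivial on the same curves as $\tilde D$. Its top self-intersection number is constant in the family, so it is big on $T_l$ as well. Therefore $X\cong(V_{l,\sigma})_s$, compatibly with the maps from $T_{l,s}$.

Finally, every component of $B+D$ is the image of a marked divisor, by (i) and (ii). There are finitely many pairs $(l,\sigma)$, so the proof is complete.
\end{proof}

\section{Induction through Mori fibre spaces}\label{s:induction}

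\subsection{The total space and the base}
We use the following elementary fact. If $L$ is very ample, a reduced divisor of $L$-degree at most $c$ is contained in a member of $|cL|$. This is seen by taking a cone over the divisor with a general vertex.

\begin{lemma}\label{l:total}
Fix $n,N,c$. Let $(Y,B)$ be a Calabi--Yau pair of dimension $n$ and index $N$. Let $f:Y\to Z$ be a contraction with $-K_Y$ big over $Z$. Let $L$ be very ample on $Z$ with $L^{\dim Z}\le c$, and let $G$ be a reduced divisor on $Z$ of degree at most $c$.

Then there is a very ample divisor $L_0$ on $Y$ such that $Y$, $\Supp B$ and the divisorial part of $f^{-1}(G)$ have bounded degree with respect to $L_Y:=L_0+f^*L$. In particular, the graphs of the morphisms $f$ lie in a bounded family.
\end{lemma}

\begin{proof}
Let $\Theta\in|f^*L|$ be general. The pair $(Y,B+\frac12\Theta)$ satisfies the hypotheses of (B3) with $\epsilon=1/(2N)$ and $J=\frac12L$. So there is a very ample $L_0$ for which $Y$, $\Supp B$ and $\Theta$ have degree at most a constant $c'$.

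Then $c'L_0-\Theta$ and $c'L_0-\Supp B$ are linearly equivalent to effective divisors. Hence
\[
L_Y^n\le(1+c')^nL_0^n,\qquad(\Supp B\,.\,L_Y^{n-1})\le c'L_Y^n.
\]
Also $f^{-1}(G)$ lies in a member of $|cf^*L|$, whose degree is at most $cL_Y^n$.
\end{proof}

For the induction, the base must carry a Calabi--Yau pair of bounded index.

\begin{lemma}\label{l:base}
Given $n,N$ there is an integer $N'$ with the following property. Let $(Y,B)$ be a $\Q$-factorial rationally connected Calabi--Yau pair of dimension $n$ and index $N$. Let $f:Y\to Z$ be a $K_Y$-Mori fibre space. Then $Z$ carries a Calabi--Yau pair of index $N'$.
\end{lemma}

\begin{proof}
We may assume that $\dim Z>0$. The variety $Z$ is $\Q$-factorial and rationally connected.

On a sufficiently high resolution of $Z$, the discriminant has normal crossing support, and its coefficients are at most $1-\delta$ by (B1). By (A), for every large $k$ the moduli part is $\Q$-linearly equivalent to a semiample divisor plus $\frac1kE$, with $E$ effective and independent of $k$. We may include $E$ in the normal crossing divisor. Take $k$ large and a general representative of the semiample part. Pushing forward gives a $\frac\delta2$-lc Calabi--Yau pair on $Z$.

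By (B2), $Z$ is isomorphic in codimension one to a variety $Z'$ with a very ample divisor $L'$ of bounded degree. Let $L\ge0$ be the transform on $Z$ of a member of $|L'|$. It is big.

Since $B\equiv-K_Y$ is effective and $f$-ample, the divisor $B+\epsilon f^*L$ is big for every $\epsilon>0$. For small rational $\epsilon$, the klt pair $(Y,B+\epsilon f^*L)$ therefore has a good minimal model $Y'$ by \cite{BCHM}. Its ample model is $\Proj$ of the section ring of $L$, which is $Z'$. We obtain a Calabi--Yau pair $(Y',B')$ of index $N$ and a contraction $Y'\to Z'$, with $-K_{Y'}\equiv B'$ big over $Z'$.

By Lemma \ref{l:total}, the diagrams $(Y',B')\to Z'$ lie in a bounded family. Apply (A) over $\bar\eta$ and spread out the resulting boundary as in \S\ref{ss:spread}. This gives a Calabi--Yau pair of bounded index on each $Z'$. Its transform on $Z$ is a Calabi--Yau pair of the same index.
\end{proof}

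\subsection{The induction}

\begin{theorem}[$=$ Theorem \ref{bounded}]
Fix $n,N$. Let $(X,B)$ be a $\Q$-factorial rationally connected Calabi--Yau pair of dimension $n$ and index $N$. Let $\Omega$ be a nonempty open set of ample classes. Then one can choose an effective $\Q$-divisor $D$ with class in $\Omega$ so that the couples $(X,\Supp(B+D))$ are bounded.
\end{theorem}

\begin{proof}
The case $n=0$ is trivial. Assume the theorem in smaller dimensions, for all indices.

Step 1. Suppose that $B\ne0$. Then $K_X$ is not pseudo-effective.

Let $\phi:X\dashrightarrow Y$ be a $K_X$-MMP of extremal rays which ends with a Mori fibre space $f:Y\to Z$. Since $N^1(Y)_\R=\R K_Y\oplus f^*N^1(Z)_\R$, there are linear maps $H\mapsto\lambda(H)$ and $H\mapsto H_Z$ on $N^1(X)_\R$ with
\[
\phi_*H+\lambda(H)K_Y\equiv f^*H_Z.
\]
The second map is onto $N^1(Z)_\R$. Let $\mathcal{W}_{\phi,f}$ be the closed set of classes $H$ such that $\lambda(H)\ge0$, $H_Z$ is nef, and $\phi$ is $(H+\lambda(H)K_X)$-nonpositive.

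Every ample class $H$ lies in one of these sets. Indeed, the $K_X$-MMP with scaling of $H$ ends with a Mori fibre space by \cite{BCHM}, and $\lambda(H)$ is the reciprocal of the last scaling number.

There are only countably many pairs $(\phi,f)$. By Baire's theorem, some $\mathcal{W}_{\phi,f}$ contains a nonempty open set $\Omega'\subset\Omega$. Fix this pair. The image $\Omega_Z$ of $\Omega'$ in $N^1(Z)_\R$ is open and consists of nef classes, hence of ample classes.

By Lemma \ref{l:base}, the induction hypothesis applies to $Z$ and $\Omega_Z$. It gives a class $H\in\Omega'$ and an effective divisor $D_Z\equiv H_Z$ with $(Z,\Supp D_Z)$ bounded. If $Z$ is a point we take $D_Z=0$. By Lemma \ref{l:total}, the couple
\[
(Y,G_Y),\qquad G_Y:=\Supp(\phi_*B+f^*D_Z),
\]
is bounded.

Resolve $\phi$ by $p:W\to X$ and $q:W\to Y$. By nonpositivity, $H+\lambda(H)K_X\equiv p_*q^*f^*D_Z+E$ with $E$ effective and $\phi$-exceptional. Thus
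\[
H\equiv\lambda(H)B+p_*q^*f^*D_Z+E.
\]
The right hand side is effective, and its push-forward to $Y$ is supported on $G_Y$. Perturbing its nonzero coefficients, we obtain a $\Q$-divisor $D$ with the same support and with class in $\Omega$. No divisor on $Y$ is exceptional over $X$. So Proposition \ref{p:family} applies with $(X',G')=(Y,G_Y)$.

Step 2. Suppose that $B=0$. Since $X$ is uniruled and $K_X\sim_\Q0$, it is not canonical. By \cite[Corollary 1.4.3]{BCHM} there is a birational morphism $\pi:X_1\to X$, with $X_1$ $\Q$-factorial, which extracts exactly one divisor $E$, of log discrepancy $a<1$. Put $B_1=(1-a)E$. Then $(X_1,B_1)$ is a Calabi--Yau pair of index $N$ with $B_1\ne0$.

Let $\Omega_1$ be the open set of ample classes on $X_1$ whose push-forward lies in $\Omega$. It is nonempty, because $-E$ is $\pi$-ample. Step 1 gives an effective $D_1$ with class in $\Omega_1$ and with $(X_1,\Supp(B_1+D_1))$ bounded. Now apply Proposition \ref{p:family} to this couple and to $D=\pi_*D_1$. Condition (iii) holds because $E=\Supp B_1$.
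\end{proof}

\section{Termination}\label{s:termination}

\subsection{Drop of the stringy function}
Let $(X,\Delta)$ be a klt pair and $W\to X$ a log resolution. Let $\sum_{i\in I}E_i$ be a simple normal crossing divisor on $W$ containing the exceptional divisors and the transform of $\Delta$. Put $a_i=A(E_i;X,\Delta)$.

For $J\subset I$ let $E_J^\circ=\bigcap_{i\in J}E_i\setminus\bigcup_{i\notin J}E_i$. Let $e_J(t)$ be its Hodge--Deligne polynomial evaluated at $u=v=t$. By Batyrev \cite{Ba}, the function
\[
\mathcal{E}(X,\Delta;t):=\sum_{J\subset I}e_J(t)\prod_{i\in J}\frac{t^2-1}{t^{2a_i}-1},\qquad t>1,
\]
does not depend on these choices. In particular, it is unchanged by a small $\Q$-factorialization. The following monotonicity is well known; its use for termination was proposed by Takahashi \cite{Ta}.

\begin{lemma}\label{l:drop}
For a step of the MMP, $\mathcal{E}(X,\Delta;t)>\mathcal{E}(X^+,\Delta^+;t)$ for all $t\gg0$.
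\end{lemma}

\begin{proof}
Use a common log resolution. By the negativity lemma, $a_i\le a_i^+$ for all $i$. At least one inequality is strict, since $K_X+\Delta$ is not nef over $V$. If $E_J^\circ$ is nonempty, then $e_J$ has positive leading coefficient. For $t\gg0$ we may therefore compare the two sums term by term.
\end{proof}

\begin{proposition}\label{p:rc}
Theorem \ref{main} holds when $X$ is rationally connected.
\end{proposition}

\begin{proof}
By Lemma \ref{l:index} we may assume that $(X,B)$ has index $N$. Let $(F,B_F)$ be a small $\Q$-factorialization of any model in the program, and let $\Delta_F$ be the transform of $\Delta$. Write
\[
B_F=\sum b_jB_j,\qquad\Delta_F=\sum d_jB_j.
\]
By Theorem \ref{bounded}, $(F,\Supp B_F)$ lies in a bounded set depending only on $n$ and $N$. In particular $B_F$ has at most $m$ components, with $m=m(n,N)$. Let $r$ be as in Lemma \ref{l:cartier}.

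The \emph{type} of a log resolution of $(F,B_F)$ is the collection of data
\[
e_J,\qquad A(E_i;F,B_F),\qquad b_j,\qquad\ord_{E_i}B_j.
\]
We claim that resolutions can be chosen with finitely many types, their number depending only on $n$ and $N$.

In a family as in \S\ref{ss:spread}, choose a relative effective Cartier divisor $\Theta$ containing the boundary, and a simultaneous log resolution which also resolves $\Theta$. The first three data and the numbers $\ord_{E_i}\Theta$ are then constant. Since $F$ is $\Q$-factorial,
\[
\ord_{E_i}B_j\in\tfrac1r\Z\cap[0,\ord_{E_i}\Theta].
\]
This proves the claim. Let $M$ be the number of types.

We have
\[
A(E_i;F,\Delta_F)=A(E_i;F,B_F)+\sum_j(b_j-d_j)\ord_{E_i}B_j.
\]
So $\mathcal{E}(F,\Delta_F;t)$ is determined by the type and the numbers $d_j$. Each $d_j$ is zero or one of the at most $m$ coefficients of $\Delta$. Thus at most $M(m+1)^m$ functions occur along the program. By Lemma \ref{l:drop}, none occurs twice.
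\end{proof}

\subsection{Reduction to the rationally connected case}

\begin{theorem}[$=$ Theorem \ref{main}]
Let $(X,B)$ be a Calabi--Yau pair of dimension $n$ with $NB$ integral. Let $(X,\Delta)$ be klt with $\Supp\Delta\subset\Supp B$. Then the length of any $(K_X+\Delta)$-MMP is bounded in terms of $n$ and $N$.
\end{theorem}

\begin{proof}
Let $\tilde X=F\times Y\to X$ be the cover in (P). It is \'etale in codimension one, so $NB_F$ is integral. By the assumption on supports, the pull-back of $\Delta$ is $\tilde\Delta=\Delta_F\times Y$, where $(F,\Delta_F)$ is klt and $\Supp\Delta_F\subset\Supp B_F$. We show that each step for $(X,\Delta)$ gives a step for $(F,\Delta_F)$.

Let $X\to V\leftarrow X^+$ be a step. Let $\tilde V$ and $\tilde X^+$ be the normalizations of $V$ and $X^+$ in the function field of $\tilde X$. Every divisor on $X^+$ appears on $X$, so $\tilde X^+\to X^+$ is \'etale in codimension one. Hence $\tilde X\to\tilde V\leftarrow\tilde X^+$ is a step for $(\tilde X,\tilde\Delta)$.

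Since $H^1(F,\mathcal{O}_F)=0$, an ample line bundle on $\tilde V$ pulls back to a product $L_F\boxtimes L_Y$. Both factors are semiample. The divisor $K_{\tilde X}+\tilde\Delta$ is numerically trivial on $\{x\}\times Y$, so no curve there is contracted. Thus $L_Y$ is ample. By the K\"unneth formula,
\[
\tilde V=V_F\times Y,
\]
where $F\to V_F$ is the contraction defined by $L_F$. This contraction is birational and is not an isomorphism.

Now $\tilde X^+$ is $\Proj$ of the log canonical algebra of $(\tilde X,\tilde\Delta)$ over $\tilde V$. As $K_Y\sim_\Q0$, in sufficiently divisible degrees this algebra is the pull-back of the log canonical algebra of $(F,\Delta_F)$ over $V_F$. Hence $\tilde X^+=F^+\times Y$, and $F\to V_F\leftarrow F^+$ is a step for $(F,\Delta_F)$.

The cover $\tilde X^+\to X^+$ is again of the form (P), so the argument can be repeated. We obtain a $(K_F+\Delta_F)$-MMP of the same length as the given program. Since $\dim F\le n$, the theorem follows from Proposition \ref{p:rc}.
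\end{proof}

\subsection{Arbitrary boundaries}\label{ss:arbitrary}
For a general boundary $\Delta$ we have no bound on the degrees of its transforms. We use minimal log discrepancies instead of the stringy function.

For a point $\xi$ of a klt pair, not necessarily closed, let $\dim\xi$ be the dimension of its closure. Let $\mld(\xi)$ be the least log discrepancy of a divisor with centre $\overline{\{\xi\}}$, with the value $0$ at the generic point. Landi's theorem \cite[Theorem 1.1]{La} is equivalent, by \cite{Am99}, to the inequality
\begin{equation}\label{e:lsc}
\mld(\xi)+\dim\xi\le\mld(\zeta)+\dim\zeta\qquad\text{for }\xi\in\overline{\{\zeta\}}.
\end{equation}
In particular $\mld(\xi)\le\dim X$. Equality holds in \eqref{e:lsc} for all $\xi$ in a dense open subset of $\overline{\{\zeta\}}$ \cite[Proposition 2.1]{Am99}.

The next argument is Shokurov's \cite{Sh04}, with a bound on the index in place of the ascending chain condition.

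\begin{proposition}\label{p:shokurov}
Fix $r>0$. There is no infinite sequence of flips of klt pairs $(X_i,\Delta_i)$ in which every $r(K_{X_i}+\Delta_i)$ is Cartier.
\end{proposition}

\begin{proof}
Suppose there is one. Let $\Phi_i\subset X_i$ be the flipping locus and $\Phi_i^+\subset X_{i+1}$ the flipped locus. Put $A_i(E)=A(E;X_i,\Delta_i)\in\frac1r\Z$. Then $A_i(E)\le A_{i+1}(E)$. The inequality is strict exactly when the centre of $E$ lies in $\Phi_i$, or equivalently in $\Phi_i^+$.

Let $\alpha_i$ be the least value of $\mld$ at a point of $\Phi_i$. These numbers lie in a finite set. After discarding finitely many flips, we find $\alpha$ with $\alpha_i\ge\alpha$ for all $i$, and with equality infinitely often. Then
\begin{equation}\label{e:flipped}
\mld(\xi)>\alpha\qquad\text{for all }\xi\in\Phi_i^+.
\end{equation}
Choose $d$ such that, for infinitely many $i$, the set $\Phi_i$ contains a point of dimension $d$ with $\mld$ equal to $\alpha$.

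Let $W_i\subset X_i$ be the closure of the set of points $\xi$ with $\dim\xi=d$ and $\mld(\xi)\le\alpha$. If $\zeta$ is a generic point of $W_i$, then generic equality in \eqref{e:lsc} gives $\mld(\zeta)+\dim\zeta\le\alpha+d$. By \eqref{e:lsc}, \emph{every} point of dimension $d$ in $W_i$ has $\mld\le\alpha$. So \eqref{e:flipped} gives
\[
\dim(W_{i+1}\cap\Phi_i^+)<d.
\]
Moreover, the flip identifies $U_i:=W_i\setminus\Phi_i$ with $W_{i+1}\setminus\Phi_i^+$.

For an algebraic set $W$, let $\rho_d(W)$ be the dimension of the subspace of Borel--Moore homology $H_{2d}^{BM}(W,\Q)$ spanned by $d$-dimensional subvarieties. The localization sequence gives
\[
\rho_d(W_{i+1})=\rho_d(U_i)\le\rho_d(W_i).
\]
The inequality is strict whenever $W_i\cap\Phi_i$ contains a $d$-dimensional subvariety, because the class of that subvariety is nonzero on the projective set $W_i$. This happens for infinitely many $i$, a contradiction.
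\end{proof}

\begin{theorem}[$=$ Theorem \ref{arbitrary}]
Let $(X,B)$ be a $\Q$-factorial rationally connected Calabi--Yau pair, and let $(X,\Delta)$ be lc. Then every sequence of $(K_X+\Delta)$-flips and divisorial contractions of extremal rays is finite.
\end{theorem}

\begin{proof}
The pair $(X,\frac12(B+\Delta))$ is klt, and its log canonical divisor is $\Q$-linearly equivalent to $\frac12(K_X+\Delta)$. So we may assume that $(X,\Delta)$ is klt. Divisorial contractions lower the Picard number, so we may also assume that all steps are flips.

The pairs $(X_i,B_i)$ along the program are $\Q$-factorial rationally connected Calabi--Yau pairs of a common index. They are bounded by Theorem \ref{bounded}. The coefficients of $\Delta_i$ are those of $\Delta$, so Lemma \ref{l:cartier} gives an integer $r$ with every $r(K_{X_i}+\Delta_i)$ Cartier. Proposition \ref{p:shokurov} completes the proof.
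\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[AHK]{AHK} V.~Alexeev, C.~Hacon and Y.~Kawamata, \emph{Termination of (many) 4-dimensional log flips}, Invent. Math. \textbf{168} (2007).

\bibitem[Am99]{Am99} F.~Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. \textbf{6} (1999).

\bibitem[Am05]{Am05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005).

\bibitem[Ba]{Ba} V.~Batyrev, \emph{Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs}, J. Eur. Math. Soc. \textbf{1} (1999).

\bibitem[Bi11]{Bi11} C.~Birkar, \emph{On existence of log minimal models II}, J. Reine Angew. Math. \textbf{658} (2011).

\bibitem[Bi12]{Bi12} C.~Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[Bi19]{Bi19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

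\bibitem[Bi23]{Bi23} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[Bi24]{Bi24} C.~Birkar, \emph{Boundedness of Fano type fibrations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDCS]{BDCS} C.~Birkar, G.~Di Cerbo and R.~Svaldi, \emph{Boundedness of elliptic Calabi--Yau varieties with a rational section}, J. Differential Geom. \textbf{128} (2024).

\bibitem[BL]{BL} H.~Blum and Y.~Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[DCS]{DCS} G.~Di Cerbo and R.~Svaldi, \emph{Birational boundedness of low-dimensional elliptic Calabi--Yau varieties with a section}, Compos. Math. \textbf{157} (2021).

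\bibitem[GLSW]{GLSW} C.~Gachet, H.-Y.~Lin, I.~Stenger and L.~Wang, \emph{The effective cone conjecture for Calabi--Yau pairs}, preprint, 2024.

\bibitem[Ha]{Ha} K.~Hashizume, \emph{Full termination of MMP for klt pairs with big boundaries}, arXiv:2609.33679.

\bibitem[HQZ]{HQZ} J.~Han, L.~Qi and Z.~Zhuang, \emph{Boundedness in general type MMP}, arXiv:2506.20183.

\bibitem[HW]{HW} C.~Hacon and P.~Wang, \emph{Termination of the K\"ahler MMP with scaling}, arXiv:2611.29683.

\bibitem[Ji]{Ji} Y.~Ji, \emph{Termination in codimension three for flips of terminal varieties with difficulty zero}, arXiv:2612.32228.

\bibitem[Ka]{Ka} Y.~Kawamata, \emph{Termination of log flips for algebraic 3-folds}, Internat. J. Math. \textbf{3} (1992).

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem[La]{La} A.~Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

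\bibitem[LT]{LT} V.~Lazi\'c and N.~Tsakanikas, \emph{On the existence of minimal models for log canonical pairs}, Publ. Res. Inst. Math. Sci. \textbf{58} (2022).

\bibitem[LZ]{LZ} Z.~Li and H.~Zhao, \emph{On the relative Morrison--Kawamata cone conjecture}, preprint, 2022.

\bibitem[MP]{MP} J.~McKernan and Y.~Prokhorov, \emph{Threefold thresholds}, Manuscripta Math. \textbf{114} (2004).

\bibitem[MW]{MW} S.~Matsumura and J.~Wang, \emph{Structure theorem for projective klt pairs with nef anti-canonical divisor}, arXiv:2105.14308.

\bibitem[OAI]{OAI} OpenAI, \emph{Termination of generalized log canonical flips on compact K\"ahler fourfolds}, preprint, 2026.

\bibitem[RC]{RC} \emph{On the cone conjecture and boundedness of rationally connected pairs}, arXiv:2612.18546.

\bibitem[SC]{SC} V.~Shokurov and S.~R.~Choi, \emph{Geography of log models: theory and applications}, Cent. Eur. J. Math. \textbf{9} (2011).

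\bibitem[Sh96]{Sh96} V.~Shokurov, \emph{3-fold log models}, J. Math. Sci. \textbf{81} (1996).

\bibitem[Sh04]{Sh04} V.~Shokurov, \emph{Letters of a bi-rationalist V: Mld's and termination of log flips}, Proc. Steklov Inst. Math. \textbf{246} (2004).

\bibitem[Ta]{Ta} N.~Takahashi, \emph{Descending chain condition for stringy invariants}, RIMS K\^oky\^uroku Bessatsu \textbf{B24} (2011).

\bibitem[XZ]{XZ} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}

\end{document}
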